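\documentclass{amsart}
\usepackage{amsthm, amssymb, mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\def\vac{|0\rangle}
\def\cH{{\mathscr H}}
\def\cR{{\mathscr R}}
\def\cO{{\mathscr O}}
\def\cZ{{\mathscr Z}}
\def\fg{{\mathfrak g}}
\def\fp{{\mathfrak p}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\Och{\Omega^{\mathrm{ch}}}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Unitarity, mirror symmetry and the chiral de Rham complex]{Unitarity,
hyperk\"ahler mirror symmetry and the chiral de Rham complex}
\author{Claude}
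\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cohomology of the chiral de Rham complex of a compact
Calabi-Yau manifold is a unitary module over the $N=2$ algebra. For a compact
hyperk\"ahler manifold we identify this vertex algebra with the cohomology of
one explicit BRST operator. It satisfies the hard Lefschetz theorem and admits
an automorphism inducing the mirror involution. For irreducible holomorphic
symplectic manifolds it is a deformation invariant, hence a birational
invariant.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{chiral de Rham complex} of Malikov, Schechtman and Vaintrob \cite{MSV}
is a sheaf $\Och_X$ of vertex superalgebras on a complex manifold $X$. A
holomorphic volume form makes its cohomology
\[ \cH(X)=\bigoplus_q \cH^q(X),\qquad \cH^q(X)=H^q(X,\Och_X), \]
into an $N=2$ superconformal vertex algebra. Its supercharacter is the elliptic
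genus \cite{BL}, and it is interpreted as the large volume limit of the
half-twisted $\sigma$-model \cite{Kapustin}. Heluani and Zabzine \cite{HZ}
extended the $N=2$ structure, in the smooth setting, to generalized Calabi-Yau
manifolds. They ended by proposing to take BRST cohomology for one of two
commuting $N=2$ structures, and to study the result under the other. In the
K\"ahler case this produces $\cH(X)$ \cite{HZ2}. Decomposing it under the
surviving supersymmetry is the last step of the program laid out in
\cite{Heluani}.

The $\sigma$-model suggests two answers. The module $\cH(X)$ should be unitary.
If $X$ is hyperk\"ahler there are no instanton corrections, so $\cH(X)$ should
not depend on the complex structure and should itself be mirror symmetric.
Neither property is visible on the sheaf. The known results are as follows. The
algebra $\cH^0(X)$ was determined by Song \cite{Song2} and Linshaw and Song
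\cite{LS}. Song \cite{Song1} found a filtration of $\cH(X)$ whose
\emph{associated graded} module is unitary. For K3 surfaces, Song \cite{Song1}
and Wendland \cite{Wendland2} computed the graded dimensions of all $\cH^q(X)$,
and the apparent independence of the complex structure for K3 surfaces and tori
was noted in \cite{Wendland1}. For toric hypersurfaces, Borisov \cite{Borisov}
obtained $\cH(X)$ as a degeneration of a mirror symmetric family of vertex
algebras.

In this article we prove both predictions, in all dimensions. For a compact
complex manifold with a holomorphic volume form, we show that $\cH(X)$ is unitary
\emph{if and only if} the first differential of the Hodge-de Rham spectral
sequence vanishes (Theorem \ref{thm:unitary}). In particular it is unitary for
every compact K\"ahler Calabi-Yau manifold.

For a compact hyperk\"ahler manifold we show that $\cH(X)$ is isomorphic, as a
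vertex algebra, to the cohomology of a single cubic operator $Q$. This operator
is built from the Atiyah class and acts on the cohomology of tensor bundles
(Theorem \ref{thm:brst}). We deduce that $\cH(X)$ is a unitary $N=4$ module,
satisfies the hard Lefschetz theorem, and has a group $SL_2\times SL_2$ of
automorphisms containing the mirror involution (Theorem \ref{thm:package}).
Finally, any two deformation equivalent irreducible holomorphic symplectic
manifolds have isomorphic vertex algebras $\cH$, and the isomorphism can be
chosen either to preserve the $N=2$ structure or to exchange it with its mirror
(Theorem \ref{thm:mirror}).

The main idea is to put Song's filtration on the twistor family. The cohomology
of the chiral de Rham complex then becomes a mixed twistor structure in the sense
of Simpson \cite{Simpson}. The weights kill all higher differentials, and they
also split the filtration compatibly with all products. The geometric input is
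Verbitsky's theory of hyperholomorphic bundles \cite{V1,V4}. Kaledin and Lehn
\cite{KL} used the same weights to prove formality of Ext algebras on K3
surfaces. The operator $Q$ has the form of the BRST differential of $N=4$ super
Yang-Mills theory \cite{BLL}, and our use of its $SL_2$ partner is modelled on
the work of Beem and Garner \cite{BG} on that differential.

In section \ref{sec:vertex} we fix notation for the $N=2$ algebra and state a
criterion for complete reducibility. Section \ref{sec:geometry} contains the
facts we need from hyperk\"ahler geometry. In section \ref{sec:sheaf} we describe
the chiral de Rham complex and its filtration. The main results are in sections
\ref{sec:unitary} and \ref{sec:hk}. The longer computations are collected in the
Appendix.

\section{Preliminaries on vertex algebras}\label{sec:vertex}

We follow \cite{Kac}. Brackets are supercommutators, and repeated tensor indices
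are summed.

\subsection{The $N=2$ algebra}
The $N=2$ algebra of central charge $3d$ has modes $L_m,J_m$ ($m\in\ZZ$) and
$G^\pm_r$ ($r\in\frac12+\ZZ$). The fields $J$ and $G^\pm$ are primary of weights
$1$ and $\frac32$ for the Virasoro field $L$, and
\begin{gather*}
[J_m,J_{m'}]=dm\,\delta_{m,-m'},\qquad [J_m,G^\pm_r]=\pm G^\pm_{m+r},\qquad
[G^\pm_r,G^\pm_s]=0,\\
[G^+_r,G^-_s]=L_{r+s}+\tfrac12(r-s)J_{r+s}+\tfrac d2(r^2-\tfrac14)\delta_{r,-s}.
\end{gather*}
The eigenvalues of $L_0$ and $J_0$ are the \emph{conformal weight} and the
\emph{charge}. Put
\[ D_r=[G^+_{-r},G^-_r]=L_0-rJ_0+\tfrac d2(r^2-\tfrac14). \]
The \emph{mirror involution} $\mu$ fixes $L$ and sends $J\mapsto-J$,
$G^\pm\mapsto G^\mp$. The \emph{spectral flow} $\varphi$ is the automorphism
\[ G^\pm_r\mapsto G^\pm_{r\mp1},\qquad J_m\mapsto J_m-d\,\delta_{m,0},\qquad
L_m\mapsto L_m-J_m+\tfrac d2\delta_{m,0}. \]
We have $\mu(D_r)=D_{-r}$ and $\varphi(D_r)=D_{r+1}$.

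We call a module \emph{admissible} if $L_0$ and $J_0$ are diagonalizable, the
charges are integers, and the conformal weights lie in $\frac12\ZZ_{\geq0}$ and
have finite multiplicities. It is \emph{unitary} if it has a positive definite
Hermitian form with $L_m^\dagger=L_{-m}$, $J_m^\dagger=J_{-m}$ and
$(G^+_r)^\dagger=G^-_{-r}$. A unitary admissible module is a direct sum of
irreducible highest weight modules, and its subquotients are unitary.

Let $M(h,j)$ be the Verma module with highest vector of conformal weight $h$ and
charge $j$. We write $\nu=w^ay^m$ for the weight $(h+a,j+m)$. The character of
$M(h,j)$ is then
\[ P=\prod_{m\geq1}\frac{(1+yw^{m-1/2})(1+y^{-1}w^{m-1/2})}{(1-w^m)^2}. \]
For $k\in\frac12+\ZZ$ put $z_k=w^{|k|}y^{\sgn k}$.

\begin{thm}[\cite{BFK}, see also \cite{KW}]\label{thm:det}
Up to a nonzero constant, the determinant of the contravariant form on
$M(h,j)_\nu$ is a finite product of powers of
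\begin{align*}
g_k&=h-kj+\tfrac{d-1}{2}(k^2-\tfrac14), && k\in\tfrac12+\ZZ,\\
f_{r,s}&=2(d-1)h-j^2+\tfrac14\bigl((d-1)r+s\bigr)^2-\tfrac14(d-1)^2,
&& r\in\ZZ_{>0},\ s\in2\ZZ_{>0}.
\end{align*}
The exponent of $g_k$ is the coefficient of $\nu$ in $Pz_k/(1+z_k)$.
\end{thm}

\begin{prop}\label{prop:criterion}
Let $d\geq2$ be an integer. Let $M$ be an admissible module such that, for every
$r\in\frac12+\ZZ$,
\begin{enumerate}
\item[(a)] the eigenvalues of $D_r$ are nonnegative;
\item[(b)] $G^+_{-r}$ and $G^-_r$ vanish on $\ker D_r$.
\end{enumerate}
Then $M$ is a direct sum of irreducible highest weight modules.
\end{prop}

The proof is given in the Appendix.

\subsection{Free fields}\label{sec:free}
Let $W$ be the vertex algebra generated by even fields $\beta_i,\alpha^i$ of
conformal weight $1$ and odd fields $b_i,c^i$ of conformal weight $\frac12$, for
$1\leq i\leq d$, with nonzero brackets
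\[ [\beta_{i,m},\alpha^j_{m'}]=m\,\delta_i^j\delta_{m,-m'},\qquad
[b_{i,r},c^j_s]=\delta_i^j\delta_{r,-s}. \]
The modes $\beta_{i,0}$ and $\alpha^i_0$ act by zero. For $m\neq0$ put
$\gamma^i_m=-\alpha^i_m/m$. The space $W$ has a positive definite Hermitian form
with $\beta_{i,m}^\dagger=\alpha^i_{-m}$ and $b_{i,r}^\dagger=c^i_{-r}$.

The group $GL_d$ acts on $W$, with $\beta_i,b_i$ transforming as vectors and
$\alpha^i,c^i$ as covectors. Its center defines a grading $W=\bigoplus_s W_s$,
which we call the \emph{degree}:
\[ \deg\beta=\deg b=1,\qquad \deg\alpha=\deg c=-1. \]
The $GL_d$-invariant vectors
\begin{equation}\label{eq:n2}
J=c^ib_i,\qquad G^+=\beta_ic^i,\qquad G^-=\alpha^ib_i
\end{equation}
generate an $N=2$ structure of central charge $3d$, for which $W$ is unitary.

For a tensor $a^i_{jk}$, symmetric in $j,k$, define an operator on $W$ by
\begin{equation}\label{eq:rho}
\rho(a)=\frac12{\sum_{m,m'}}'\,a^i_{jk}\,\gamma^j_m\gamma^k_{m'}\beta_{i,-m-m'}
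+{\sum_m}'\,a^i_{jk}\,\gamma^j_m\,(c^kb_i)_{-m}.
\end{equation}
The prime means that terms containing a zero mode of $\beta$ or $\gamma$ are
omitted. The factors in each term then supercommute, so no ordering is needed.
The map $\rho$ is $GL_d$-equivariant. The operator $\rho(a)$ preserves conformal
weight and charge and has degree $-1$. In particular $\rho(a)\vac=0$.

Now let $d=2n$, and let $(\sigma_{ij})$ be the standard symplectic matrix, which
is real and orthogonal. The vectors \eqref{eq:n2} together with
\[ J^+=\tfrac12\sigma_{ij}c^ic^j,\qquad J^-=\tfrac12\sigma_{ij}b_jb_i \]
are invariant under $Sp(2n,\CC)$ and generate an $N=4$ structure. We have
$(J^+_m)^\dagger=J^-_{-m}$. An $N=4$ module is called unitary if this relation
holds in addition to the previous ones.

Two commuting copies $G_B$ and $G_F$ of $SL_2(\CC)$ act on $W$ by automorphisms
that commute with $Sp(2n,\CC)$. The group $G_B$ acts on each pair
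$(\alpha^j,\sigma_{jk}\beta_k)$ by its standard representation and fixes the
fermions. The group $G_F$ acts in the same way on each pair
$(c^j,\sigma_{jk}b_k)$ and fixes the bosons. Their subgroups $SU(2)$ act
unitarily, and contain the Weyl elements
\begin{equation}\label{eq:weyl}
u_B:\ \alpha^j\mapsto\sigma_{jk}\beta_k,\ \ \beta_j\mapsto\sigma_{jk}\alpha^k,
\qquad
u_F:\ c^j\mapsto\sigma_{jk}b_k,\ \ b_j\mapsto\sigma_{jk}c^k .
\end{equation}
By \eqref{eq:n2}, the product $u_Bu_F$ induces the mirror involution.

\section{Preliminaries on geometry}\label{sec:geometry}

Let $X$ be a compact hyperk\"ahler manifold of complex dimension $d=2n$, with
holomorphic tangent bundle $T$ and holomorphic symplectic form $\sigma$. We use
unitary frames $\{e_i\}$ of $T$ in which $\sigma$ has the standard matrix. Write
$R^i_{jk\bar l}$ for the curvature. Then
\begin{equation}\label{eq:curv}
\sigma_{hi}R^i_{jk\bar l}\ \text{ is symmetric in }h,j,k,\qquad
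\overline{R^{i'}_{j'k'\bar l'}}
=\sigma_{ii'}\sigma_{jj'}\sigma_{kk'}\sigma_{ll'}R^i_{jk\bar l}.
\end{equation}
The first property holds because the metric is K\"ahler with holonomy in $Sp(n)$.
The second says that the Riemann tensor is real and invariant under the complex
structure that sends $e_i$ to $\sigma_{ii'}\bar e_{i'}$.

Let $\theta^l$ be exterior multiplication by the $(0,1)$-form $\bar e^l$, and let
$\iota_l$ be its adjoint. The operator
$\bar\sigma\wedge{}=\frac12\sigma_{lm}\theta^l\theta^m$ and its adjoint generate
an action of a third copy $G_S$ of $SL_2(\CC)$ on $\bigwedge^{0,\bullet}$. The
$(0,q)$-forms have weight $q-n$. Under conjugation, each pair
$(\theta^l,\sigma_{lm}\iota_m)$ spans a standard representation. The Weyl element
$u_S$ sends $\theta^l$ to $\sigma_{lm}\iota_m$.

We recall the twistor family \cite{HKLR}. The complexified real tangent bundle of
$X$ is $E\otimes\CC^2$, where $E$ has rank $2n$ and carries an
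$Sp(n)$-connection. A point $t=[v]\in\PP^1$ defines a complex manifold $X_t$ with
$T^{0,1}=E\otimes v$, and $X$ is one of these. They are the fibers of a
holomorphic submersion $\pi:Z\to\PP^1$, with $Z=X\times\PP^1$ as a smooth
manifold. Let $B$ be the bundle associated with $E$ and a finite dimensional
representation of $Sp(n)$. Its connection makes its pull-back to $Z$ a
holomorphic bundle, which we also denote by $B$. The relative tangent bundle is
\begin{equation}\label{eq:Tpi}
T_\pi\simeq E\otimes\pi^*\cO(1).
\end{equation}

\begin{prop}[Verbitsky, \cite{V1} and {\cite[Prop.~6.3]{V4}}]\label{prop:pure}
\hfill
\begin{enumerate}
\item The group $G_S$ preserves the harmonic $(0,\bullet)$-forms on $X$ with
values in $B$.
\item The sheaf $R^q\pi_*B$ is a direct sum of copies of $\cO(q)$, and its fiber
at $t$ is $H^q(X_t,B)$.
\end{enumerate}
\end{prop}

\begin{proof}
We recall the argument. A nonzero $v\in\CC^2$ identifies the Dolbeault complex of
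$B$ on $X_{[v]}$ with the sections of $\bigwedge^\bullet E^*\otimes B$, with
differential $\bar\partial_v=\theta^a\nabla_{e_a\otimes v}$. The curvature of
this bundle has the form $F(e,e')\det(v,v')$ with $F$ symmetric. For $|v|=1$ the
Weitzenb\"ock formula gives
\[ [\bar\partial_v,\bar\partial_v^\dagger]
=\tfrac12\nabla^\dagger\nabla\pm\sigma_{bc}\,\theta^a\iota_b\,F(e_a,e_c), \]
with a sign fixed by the conventions. This self-adjoint operator does not depend
on $v$. It commutes with $\bar\sigma\wedge{}$, because $\bar\sigma$ is parallel
and $F$ is symmetric. This proves (1).

It also shows that the harmonic sections of $\bigwedge^qE^*\otimes B$ are the
same for all $v$, and are killed by every $\bar\partial_v$. The antiholomorphic
tangent bundle along the fibers is $E\otimes\pi^*\cO(-1)$. Hence such a section
defines a $\bar\partial$-closed $(0,q)$-form on $Z$ with values in
$B\otimes\pi^*\cO(-q)$. A basis of harmonic sections gives a basis of the
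cohomology of every fiber. By Grauert's theorem, $(R^q\pi_*B)(-q)$ is a trivial
bundle with the stated fibers.
\end{proof}

An \emph{irreducible holomorphic symplectic manifold} is a simply connected
compact K\"ahler manifold whose space of holomorphic $2$-forms is spanned by a
symplectic form.

\begin{thm}\label{thm:paths}
\hfill
\begin{enumerate}
\item {\upshape(\cite[Thm.~3.2]{V2}, see also \cite[\S5]{Markman})} If $X$ and
$Y$ are deformation equivalent irreducible holomorphic symplectic manifolds, there
is a finite sequence $X=X^{(0)},\dots,X^{(k)}=Y$ in which any two consecutive
terms are isomorphic to fibers of one twistor family.
\item {\upshape(\cite{Huybrechts})} Bimeromorphic irreducible holomorphic
symplectic manifolds are deformation equivalent.
\end{enumerate}
\end{thm}

\section{Sheaves of vertex algebras}\label{sec:sheaf}

Let $X$ be a compact complex manifold of dimension $d$. On a chart with
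coordinates $x^i$ one has $\Och_X=W\otimes\cO_X$. The modes of section
\ref{sec:free} act on $W$, except that now $\beta_{i,0}=\partial/\partial x^i$.
We also set $\gamma^i_0=x^i$ and $\gamma^i(z)=\sum_m\gamma^i_mz^{-m}$. The field
of a function $f$ is the Taylor expansion of $f(\gamma(z))$ at $\gamma_0$. Two
charts with $\tilde x=g(x)$ and $A^j_i=\partial x^j/\partial\tilde x^i$ are glued
by \cite{MSV}
\begin{equation}\label{eq:glue}
\tilde\gamma^i=g^i(\gamma),\quad \tilde c^i=(\partial_jg^i)c^j,\quad
\tilde b_i=A^j_ib_j,\quad
\tilde\beta_i=A^j_i\beta_j+\bigl((\partial_kA^j_i)c^k\bigr)b_j .
\end{equation}
The functions and the $c^i_{-1/2}$ generate a subsheaf $\Omega^\bullet_X$. The
functions and the $b_{i,-1/2}$ generate a subsheaf $\bigwedge^\bullet T$. The
conformal weight zero part is $\cO_X$. We work with one conformal weight at a
time, and $\cH(X)$ is the direct sum over all conformal weights.

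\subsection{The filtration}
On a chart put $F_s=\bigoplus_{s'\leq s}W_{s'}\otimes\cO_X$. Up to reindexing by
the charge, this is the filtration of \cite{Song1}. It is finite in each
conformal weight.

The nonzero modes of $\beta$ and $\gamma$ have degrees $1$ and $-1$, while
$\beta_0$ and $\gamma_0$ have degree $0$. Therefore the field of $w\otimes f$ is
$f$ times the field of $w$ in $W$, plus terms of lower degree. It follows that
every product $a_{(m)}a'$ maps $F_s\times F_{s'}$ into $F_{s+s'}$. By
\eqref{eq:glue}, the filtration does not depend on the chart, and the leading
terms of the generators transform as tensors. Thus
\[ \gr_s\Och_X=W_s(T), \]
the vector bundle associated with $T$ and the representation $W_s$ of $GL_d$. The
products on $\gr\Och_X=W(T)$ are $\cO_X$-linear and are given fiberwise by those
of $W$. We refer to the image of a section of $F_s$ in $\gr_s$ as its
\emph{symbol}.

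We obtain a spectral sequence of vertex algebras with
\[ E_1=K(X):=H^\bullet(X,W(T)),\qquad E_\infty=\gr\cH(X). \]
The differential $d_r$ is an odd derivation. It raises the cohomological degree
$q$ by $1$ and lowers the degree $s$ by $r$. In particular $\cH(X)$ is finite
dimensional in each conformal weight.

The Atiyah class of $X$ is an element $\mathrm{At}\in H^1(X,S^2T^*\otimes T)$. It
is represented by the differences of the flat connections defined by coordinate
charts. For a K\"ahler metric it is also represented, up to a constant, by the
curvature \cite{Kapranov}. Applying \eqref{eq:rho} fiberwise gives a class
$\rho(\mathrm{At})\in H^1(X,\End W(T))$.

\begin{lem}\label{lem:d1}
Up to an overall sign, $d_1$ is the operator $Q=\rho(\mathrm{At})\cup{}$ on
$K(X)$.
\end{lem}

The proof is in the Appendix. A related description of the Dolbeault differential
of $\Och_X$ in terms of curvature is given in \cite{Song2}.

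\subsection{Spectral flow}
Suppose that $X$ has a nowhere vanishing holomorphic $d$-form $\omega$, and use
charts in which $\omega=dx^1\wedge\dots\wedge dx^d$. The vectors \eqref{eq:n2}
then glue to global sections of $F_0$ \cite{MSV}. They make each $\cH^q(X)$ an
admissible $N=2$ module of central charge $3d$.

\begin{lem}\label{lem:flow}
There is an automorphism $U$ of $\Och_X$, as a sheaf of vector spaces, such that
$UG^\pm_rU^{-1}=(-1)^{d-1}G^\pm_{r\mp1}$. In particular $UD_rU^{-1}=D_{r+1}$.
\end{lem}

\begin{proof}
On a chart, let $U$ be the shift operator of the boson-fermion correspondence
\cite[Ch.~5]{Kac}. It acts only on the fermions, sends $\vac$ to
$\omega=c^1\cdots c^d$, and conjugates $c^i_r$ and $b_{i,r}$ to
$(-1)^{d-1}c^i_{r-1}$ and $(-1)^{d-1}b_{i,r+1}$. This gives the stated relation.
The correspondence also gives
\[ Y(\omega,z)=\exp\Bigl(\sum_{m>0}\frac{J_{-m}}{m}z^m\Bigr)\,U\,z^{J_0}
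\exp\Bigl(-\sum_{m>0}\frac{J_m}{m}z^{-m}\Bigr). \]
This formula determines $U$ from the global sections $\omega$ and $J$, so $U$ is
independent of the chart.
\end{proof}

\section{Unitarity}\label{sec:unitary}

\begin{thm}\label{thm:unitary}
Let $X$ be a compact complex manifold of dimension $d\geq2$ with a nowhere
vanishing holomorphic $d$-form, and fix $q$. The following are equivalent:
\begin{enumerate}
\item $\cH^q(X)$ is a unitary $N=2$ module.
\item The map $\partial:H^q(X,\Omega^p_X)\to H^q(X,\Omega^{p+1}_X)$ is zero for
all $p$.
\end{enumerate}
When they hold, the irreducible module of highest weight $(p/2,p)$ occurs in
$\cH^q(X)$ with multiplicity $h^{p,q}(X)$. If $X$ is K\"ahler, they hold for all
$q$.
\end{thm}

\begin{proof}
The kernel of $D_{1/2}=L_0-\frac12J_0$ on $\Och_X$ is the direct summand
$\Omega^\bullet_X$. On this subsheaf, \eqref{eq:n2} gives $G^+_{-1/2}=\partial$
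and $G^-_{1/2}=0$. So (2) is condition (b) of Proposition \ref{prop:criterion}
for $M=\cH^q(X)$ and $r=\frac12$. By Lemma \ref{lem:flow}, it is equivalent to
condition (b) for all $r$. In a unitary module
\[ (v,D_rv)=\|G^+_{-r}v\|^2+\|G^-_rv\|^2, \]
so (1) implies (2).

Conversely, assume (2). Decompose $W$ into irreducible representations
$S_\lambda$ of $GL_d$. Then
\[ H^q(X,W(T))=\bigoplus_\lambda H^q(X,S_\lambda(T))\otimes
\Hom_{GL_d}(S_\lambda,W), \]
and the $N=2$ algebra acts on the second factors, which are unitary modules. Hence
the subquotient $\gr\cH^q(X)$ is unitary, as in \cite{Song1}. In particular
condition (a) holds on $\cH^q(X)$. By Proposition \ref{prop:criterion},
$\cH^q(X)$ is a direct sum of irreducible modules. The $F_s$ induce a filtration
by submodules which is finite in each conformal weight. Each irreducible summand
therefore embeds in $\gr\cH^q(X)$, and so it is unitary. This proves (1).

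The space of weight $(p/2,p)$ is $H^q(X,\Omega^p_X)$. It is killed by
$G^-_{1/2}$, and also by the other positive modes, since these lower the
eigenvalue of $D_{1/2}$. It thus consists of highest weight vectors, which gives
the multiplicity. Finally, (2) holds on a compact K\"ahler manifold by Hodge
theory.
\end{proof}

\begin{ex}
The Iwasawa manifold has a holomorphic volume form and a holomorphic $1$-form that
is not closed. Hence $\cH^0(X)$ is not unitary, although its associated graded
module is. So unitarity is not a formal consequence of the filtration.
\end{ex}

\section{Hyperk\"ahler manifolds}\label{sec:hk}

In this section $X$ is a compact hyperk\"ahler manifold of complex dimension $2n$.
The form $\sigma$ and the corresponding bivector are global sections
$J^+\in F_{-2}$ and $J^-\in F_2$ of $\Och_X$. The symbols of $J,G^\pm,J^\pm$ are
the invariant vectors of section \ref{sec:free}. All isomorphisms and
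automorphisms below preserve the cohomological degree $q$.

\subsection{The BRST complex}

\begin{thm}\label{thm:brst}
\hfill
\begin{enumerate}
\item The spectral sequence of section \ref{sec:sheaf} degenerates at $E_2$, and
there is an isomorphism of vertex algebras
\[ \cH(X)\simeq H\bigl(K(X),Q\bigr) \]
which sends $J,G^\pm,J^\pm$ to their symbols.
\item For any two fibers $X_t$, $X_{t'}$ of the twistor family there is an
isomorphism of vertex algebras $\cH(X_t)\simeq\cH(X_{t'})$ preserving $J$ and
$G^\pm$.
\end{enumerate}
\end{thm}

\begin{proof}
Use local coordinates $(x^1,\dots,x^d,t)$ on $Z$, where $t$ is a coordinate on
$\PP^1$. Glue the sheaves $W\otimes\cO_Z$ by \eqref{eq:glue}, treating $t$ as a
parameter. The cocycle condition holds because it holds on each fiber. We get a
filtered sheaf $\Och_\pi$ of vertex algebras over $\pi^{-1}\cO_{\PP^1}$, with
restriction maps to each $\Och_{X_t}$. Put $\cR^q=R^q\pi_*\Och_\pi$. This is a
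filtered $\cO_{\PP^1}$-module, and the products on $\cR=\bigoplus_q\cR^q$ are
$\cO_{\PP^1}$-bilinear and respect the filtration.

\emph{Step 1: degeneration.} The center of $GL_d$ acts on $W_s$ with weight $s$.
So \eqref{eq:Tpi} gives
\[ \gr_s\Och_\pi=W_s(E)\otimes\pi^*\cO(s). \]
Consider the spectral sequence of $\cO_{\PP^1}$-modules that converges to $\cR$.
By Proposition \ref{prop:pure}, the term of $E_1$ in bidegree $(q,s)$ is a sum of
copies of $\cO(q+s)$. The differential $d_r$ maps bidegree $(q,s)$ to
$(q+1,s-r)$.

For $r=1$ the source and target are sums of copies of the same line bundle, so
$d_1$ is a constant matrix. The term of $E_2$ in bidegree $(q,s)$ is therefore
again a sum of copies of $\cO(q+s)$. For $r\geq2$ there are no nonzero maps
$\cO(q+s)\to\cO(q+s+1-r)$, so $d_r=0$. Thus, in each conformal weight, $\cR^q$ is
a vector bundle filtered by subbundles, and
\begin{equation}\label{eq:mixed}
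\gr_s\cR^q\ \text{ is a direct sum of copies of }\ \cO(q+s).
\end{equation}

Restriction to $X_t$ is a morphism of spectral sequences. It identifies the fiber
of $E_1$ at $t$ with $K(X_t)$, by Proposition \ref{prop:pure}. Since $d_1$ has
constant rank, it also identifies the fiber of $E_2$ with the second page for
$X_t$. Hence the spectral sequence of $X_t$ degenerates at $E_2$. The map from the
fiber $\cR_t$ to $\cH(X_t)$ is bijective on the associated graded, so it is an
isomorphism of filtered vertex algebras. By Lemma \ref{lem:d1},
\[ (\gr\cR)_t=\gr\cH(X_t)=H\bigl(K(X_t),Q\bigr). \]

\emph{Step 2: a multiplicative splitting.} Choose a point $\infty\in\PP^1$
different from $t$ and $t'$, and a local coordinate $\zeta$ vanishing there.
Inside the sheaf of sections of $\cR^q$ with arbitrary poles at $\infty$, define
\[ \widetilde\cR^q=\sum_s\,(F_s\cR^q)\bigl(-(q+s)\cdot\infty\bigr). \]
Both $q$ and $s$ are additive under products. So
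$\widetilde\cR=\bigoplus_q\widetilde\cR^q$ is closed under all products and
contains the vacuum. It agrees with $\cR$ away from $\infty$.

Near $\infty$, split the filtration as $\cR^q=\bigoplus_s\mathscr G_s$. Then
$\widetilde\cR^q=\bigoplus_s\zeta^{q+s}\mathscr G_s$. Thus $\widetilde\cR^q$ is a
filtered vector bundle with successive quotients
\[ \mathscr T^q_s=(\gr_s\cR^q)\bigl(-(q+s)\cdot\infty\bigr). \]
These are trivial by \eqref{eq:mixed}. Since $H^1(\PP^1,\cO)=0$, the bundle
$\widetilde\cR^q$ is trivial too. Hence evaluation at any point of $\PP^1$ is an
isomorphism of vertex algebras from $\Gamma(\PP^1,\widetilde\cR)$ to the fiber.
Evaluating at $t$ and $t'$ gives $\cH(X_t)\simeq\cH(X_{t'})$.

Now evaluate at $\infty$. The multiplicative map
\[ \bigoplus_{q,s}\zeta^{q+s}F_s\cR^q\longrightarrow
\widetilde\cR/\zeta\widetilde\cR \]
is onto. By the local splitting, its kernel is
$\bigoplus_{q,s}\zeta^{q+s}(F_{s-1}\cR^q+\zeta F_s\cR^q)$. So the fiber of
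$\widetilde\cR$ at $\infty$ is, as a vertex algebra, the fiber of
$\mathscr T=\bigoplus\mathscr T^q_s$ at $\infty$. The bundle of vertex algebras
$\mathscr T$ is also trivial. We obtain isomorphisms of vertex algebras
\begin{equation}\label{eq:chain}
\cH(X_t)\simeq\Gamma(\PP^1,\widetilde\cR)\simeq\widetilde\cR_\infty
=\mathscr T_\infty\simeq\Gamma(\PP^1,\mathscr T)\simeq\gr\cH(X_t).
\end{equation}

\emph{Step 3: the generators.} Let $a$ be a global section of
$(F_s\cR^q)(-(q+s)\cdot\infty)$. Its value in
$\widetilde\cR_\infty=\mathscr T_\infty$ is the value of its symbol, which is a
global section of $\mathscr T^q_s$. So \eqref{eq:chain} sends $a(t)$ to the symbol
of $a(t)$.

Locally on $\PP^1$ there is a fiberwise holomorphic volume form, unique up to a
function of $t$. The vectors \eqref{eq:n2} are $GL_d$-invariant, so they do not
depend on this function. They are therefore global sections of $F_0\cR^0$. By
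\eqref{eq:Tpi}, the symplectic form of $E$ extends $J^+$ and $J^-$ to global
sections of $(F_{-2}\cR^0)(2\cdot\infty)$ and $(F_2\cR^0)(-2\cdot\infty)$. This
proves the assertions about the generators in both (1) and (2).
\end{proof}

\begin{rem}
The Atiyah class makes $T[-1]$ a Lie algebra with an invariant form in the derived
category of $X$ \cite{Kapranov,RW}. Replace it by a reductive Lie algebra $\fg$,
and replace $H^\bullet(X,-)$ by $\fg$-invariants. The shift reverses parities, so
$\beta,\gamma$ become ghosts and $b,c$ become adjoint symplectic bosons. Formula
\eqref{eq:rho} becomes the relative BRST differential that defines the chiral
algebra of $N=4$ super Yang-Mills theory \cite{BLL}, and the central charge $3d$
becomes $-3\dim\fg$. In this sense $\cH(X)$ is the Rozansky-Witten version of that
chiral algebra. We do not use this interpretation in the proofs.
\end{rem}

\subsection{Hodge theory and mirror symmetry}

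\begin{thm}\label{thm:package}
\hfill
\begin{enumerate}
\item Each $\cH^q(X)$ is a unitary $N=4$ module of central charge $6n$.
\item For $0\leq k\leq n$, the $k$-th power of the normally ordered product with
$\bar\sigma\in H^2(X,\cO_X)$ is an isomorphism $\cH^{n-k}(X)\to\cH^{n+k}(X)$.
\item The group $G_B\times G_F$ acts on the vertex algebra $\cH(X)$ by
automorphisms, extending its action on the $N=4$ subalgebra of $W$. In particular
the automorphism $u_Bu_F$ sends $J$ to $-J$ and $G^\pm$ to $G^\mp$.
\end{enumerate}
\end{thm}

The proof is in the Appendix. Note that $G_B$ does not commute with $Q$, so its
action on $\cH(X)$ does not come from an action on the complex $(K(X),Q)$.

\begin{thm}\label{thm:mirror}
Let $X$ and $Y$ be irreducible holomorphic symplectic manifolds which are
deformation equivalent, or bimeromorphic. Then there are isomorphisms of vertex
algebras $\Phi,\Psi:\cH(X)\to\cH(Y)$ such that
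\[ \Phi(J)=J,\quad \Phi(G^\pm)=G^\pm,\qquad\quad
\Psi(J)=-J,\quad \Psi(G^\pm)=G^\mp . \]
\end{thm}

\begin{proof}
Join $X$ to $Y$ by Theorem \ref{thm:paths}, and let $\Phi$ be the composition of
the isomorphisms of Theorem \ref{thm:brst}(2). Put $\Psi=\Phi\circ u_Bu_F$.
\end{proof}

\begin{rem}\hfill
\begin{enumerate}
\item The map $\Psi$ sends $\ker D_{1/2}$ to $\ker D_{-1/2}$. It therefore
restricts to a ring isomorphism
$H^\bullet(X,\Omega^\bullet_X)\simeq H^\bullet(Y,\bigwedge^\bullet T)$ between the
A-model of $X$ and the B-model of $Y$. Mirror symmetry for these rings, within a
deformation class, is due to Verbitsky \cite{V3}. Theorem \ref{thm:mirror} extends
it to the whole vertex algebra.
\item The chiral Hodge-elliptic genus of \cite{Wendland2} records the dimensions
of the weight spaces of each $\cH^q(X)$. It is thus a deformation invariant of
irreducible holomorphic symplectic manifolds. This was known for K3 surfaces.
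\end{enumerate}
\end{rem}

\begin{ex}
Deformation invariance fails for general Calabi-Yau manifolds. The part of
$\Och_X$ of conformal weight $1$ and charge $0$ has graded pieces $T$, $\End T$
and $T^*$. The operator $G^+_{-1/2}$, applied to $T\subset\Och_X$, splits the
quotient $T$. The operator $G^+_{1/2}$ gives a retraction onto the subsheaf $T^*$.
Hence this part of $\cH^1(X)$ has dimension $h^1(T)+h^1(\End T)+h^1(T^*)$. The
number $h^1(\End T)$ jumps in some families of Calabi-Yau threefolds \cite{AMP},
while the other two are constant.
\end{ex}

\section{Concluding remarks}

The isomorphisms of Theorem \ref{thm:mirror} depend on a chain of twistor families
and on an auxiliary point in each of them. We do not claim that they are
canonical. A closed chain gives an automorphism of $\cH(X)$. It would be
interesting to determine the group that these automorphisms generate, especially
for K3 surfaces, where $\cH^1(X)$ carries the multiplicities of Mathieu moonshine
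\cite{Song1,Wendland2}.

The proof of Theorem \ref{thm:unitary} uses only the filtration, the spectral flow
and Hodge degeneration. We expect it to apply to the half-twisted models of
generalized K\"ahler manifolds considered in \cite{HZ,HZ2}, but we have not proved
this here.

\appendix
\section{Proofs of the main results}

\subsection{Complete reducibility}
Let $\fp$ be the subalgebra spanned by the center, by $L_m$ and $J_m$ for
$m\geq0$, by $G^+_r$ for $r\geq-\frac12$, and by $G^-_r$ for $r\geq\frac12$. For
$j,d\in\CC$, let $C(j)$ be the module induced from the one dimensional $\fp$-module
$\CC v$ on which $L_0=j/2$, $J_0=j$, and the other modes vanish. It is a quotient
of $M(j/2,j)$. Let $V$ be the quotient of $C(0)$ by the submodule generated by
$G^-_{-1/2}v$.

The automorphism $\tau=\varphi\mu$ preserves $\fp$. Twisting by $\tau$ turns $C(j)$
into $C(d-j)$, and permutes the weight spaces in a way that does not depend on $j$
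or $d$.

\begin{lem}\label{lem:irred}
Let $d\geq2$ be an integer. Then $V$ is irreducible, and so is $C(j)$ for every
integer $0<j<d$.
\end{lem}

\begin{proof}
The corank of a polynomial matrix is at most the order of vanishing of its
determinant. Suppose that none of the factors $f_{r,s}$ of the determinant in
weight $\nu$ vanishes at $(h,j,d)$. Varying $h$ in Theorem \ref{thm:det}, we see
that the irreducible quotient of $M(h,j)$ has dimension in weight $\nu$ at least
the coefficient of $\nu$ in
\begin{equation}\label{eq:bound}
P\cdot\Bigl(1-\sum_{k\,:\,g_k=0}\frac{z_k}{1+z_k}\Bigr).
\end{equation}

At $h=j=0$ all $f_{r,s}$ are positive, and only $g_{\pm1/2}$ vanish. Since
$z_{1/2}z_{-1/2}=w$, the series \eqref{eq:bound} equals
$P(1-w)/(1+z_{1/2})(1+z_{-1/2})$. This series counts the ordered monomials that
contain none of $L_{-1}$, $G^\pm_{-1/2}$, and these monomials span $V$. So $V$ is
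irreducible.

The character of $C(j)$ is $P/(1+z_{1/2})$. Let $\delta_\nu(j,d)$ be the
determinant of the contravariant form on $C(j)_\nu$ in a monomial basis. It is a
polynomial in $j$ and $d$. By \eqref{eq:bound}, it is nonzero wherever $g_{1/2}$
is the only factor in weight $\nu$ that vanishes at $h=j/2$. For $h=j/2$ we have
\[ g_k=(k-\tfrac12)\Bigl(\tfrac12(d-1)(k+\tfrac12)-j\Bigr),\qquad
f_{1,2}=(d-j)(j+1). \]
Fix integers $0<j_0<d_0$. At $(j_0,d_0)$ we have $f_{r,s}\geq f_{1,2}>0$. Among the
$g_k$ with $k\neq\frac12$, only $g_{3/2}=d-1-j$ can vanish there. So in a
neighborhood of $(j_0,d_0)$ in $\CC^2$, the zero set of $\delta_\nu$ lies in the
line $j=d-1$.

The radical of the form is the maximal proper submodule, so it is preserved by the
twist $\tau$. Apply the previous paragraph at $(d_0-j_0,d_0)$ to the corresponding
weight. It follows that near $(j_0,d_0)$ the zero set of $\delta_\nu$ also lies in
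the line $j=1$. A polynomial on $\CC^2$ has no isolated zeros. Hence
$\delta_\nu(j_0,d_0)\neq0$ for all $\nu$, and $C(j_0)$ is irreducible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
We first show that an admissible highest weight module $N$ satisfying (a) and (b)
is irreducible. Let $v$ be its highest vector, of weight $(h,j)$. Put
$v_{1/2}=v$, and $v_{k+1}=G^+_{-k}v_k$ for $k\geq\frac12$. The vector $G^-_kv_k$ is
zero, since its weight does not occur in $M(h,j)$. Computing the weight of $v_k$
gives
\[ D_kv_k=g_kv_k,\qquad\text{and hence}\qquad G^-_kv_{k+1}=g_kv_k. \]
Define $v_k$ for $k<0$ in the same way with $G^+$ and $G^-$ exchanged. Again
$D_kv_k=g_kv_k$.

Suppose that no $g_k$ vanishes. Then all $v_k$ are nonzero, so all $g_k$ are
positive by (a). Choose $k$ with $|(d-1)k-j|\leq\frac12(d-1)$. The identity
\[ 2(d-1)g_k=2(d-1)h-j^2+\bigl((d-1)k-j\bigr)^2-\tfrac14(d-1)^2 \]
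shows that $2(d-1)h-j^2>0$. So all $f_{r,s}$ are positive, and $N=M(h,j)$ is
irreducible.

Otherwise choose $k$ with $g_k=0$ and $|k|$ minimal. Then $v'=v_k$ generates $N$,
and $D_kv'=0$. Twisting by $\varphi$ or $\mu$ does not affect (a), (b),
integrality of the charges, or irreducibility. So we may assume that
$D_{1/2}v'=0$. By (b), the modes $G^+_{-1/2}$ and $G^-_{1/2}$ kill $v'$. The
remaining modes in $\fp$, other than $L_0$ and $J_0$, lower the eigenvalue of
$D_{1/2}$, so they kill $v'$ by (a). Thus $N$ is a quotient of $C(j')$, where $j'$
is the charge of $v'$. We have
\[ D_{-1/2}v'=j'v',\qquad D_{3/2}v'=(d-j')v', \]
so $0\leq j'\leq d$ by (a). If $0<j'<d$, then $N$ is irreducible by Lemma
\ref{lem:irred}. If $j'=d$, twisting by $\tau$ reduces to the case $j'=0$. If
$j'=0$, then (b) gives $G^-_{-1/2}v'=0$, so $N=V$ is irreducible.

Now let $h$ be the lowest conformal weight of $M$, and $M_h$ its eigenspace. The
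submodule $S$ generated by $M_h$ is a sum of highest weight modules. By the above,
it is a direct sum of irreducible modules of lowest conformal weight $h$. The
contragredient module $M^\vee$ also satisfies (a) and (b). So the same holds for
the submodule $S'\subset M^\vee$ generated by $M_h^\vee$.

The annihilator $S'^\perp\subset M$ meets $M_h$ trivially, whereas every nonzero
submodule of $S$ meets $M_h$. Hence $S\cap S'^\perp=0$. The quotient
$M/S'^\perp\simeq S'^\vee$ is generated by the image of $M_h$. Hence
$M=S\oplus S'^\perp$. The lowest conformal weight of $S'^\perp$ is at least
$h+\frac12$, and we conclude by repeating the argument.
\end{proof}

\subsection{The first differential}

\begin{proof}[Proof of Lemma \ref{lem:d1}]
Each chart $x$ gives a splitting $\psi_x:W_s(T)\to F_s$ of the symbol map. The
differential $d_1$ is the cup product with the \v Cech cocycle
\[ \psi_{\tilde x}-\psi_x:\ W_s(T)\longrightarrow F_{s-1}/F_{s-2}=W_{s-1}(T). \]
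We compute this map.

Let $\xi$ be a mode of $b$ or $c$, or a nonzero mode of $\beta$ or $\gamma$, and
let $e=\pm1$ be its degree. Let $\tilde\xi$ be the corresponding mode in the chart
$\tilde x$. Expanding \eqref{eq:glue} by degree, we write
\[ \tilde\xi=\xi^{(0)}+\xi^{(1)}+(\text{terms of degree}\leq e-2), \]
where $\xi^{(0)}$ and $\xi^{(1)}$ have degrees $e$ and $e-1$. The operator
$\beta_0$ occurs only in $\tilde\beta_m$, and there it is multiplied by the $m$-th
mode of a function. As $m\neq0$, such terms have degree at most $-1=e-2$. So
$\xi^{(0)}$ and $\xi^{(1)}$ are $\cO_X$-linear. The cocycle is therefore
$\cO_X$-linear, and we may compute it at one point.

Affine changes of coordinates do not change the splitting. We may thus assume that
the point is $x=0$ and that
$\tilde x^i=x^i+\frac12a^i_{jk}x^jx^k+O(|x|^3)$. At $x=0$ we then have
$\xi^{(0)}=\xi$, and
\begin{align*}
(\gamma^i_m)^{(1)}&=\tfrac12{\sum}'a^i_{jk}\gamma^j_{m'}\gamma^k_{m-m'}, &
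(c^i_r)^{(1)}&={\sum}'a^i_{jk}\gamma^j_{m'}c^k_{r-m'},\\
(\beta_{j,m})^{(1)}&=-{\sum}'a^i_{jk}\gamma^k_{m'}\beta_{i,m-m'}
-a^i_{jk}(c^kb_i)_m, &
(b_{k,r})^{(1)}&=-{\sum}'a^i_{jk}\gamma^j_{m'}b_{i,r-m'},
\end{align*}
with sums over $m'$. Comparing with \eqref{eq:rho}, we find
$\xi^{(1)}=[\rho(a),\xi]$ in all four cases. Since $\rho(a)\vac=0$, the Leibniz
rule shows that $\psi_{\tilde x}-\psi_x=\rho(a)$ on every monomial. The tensor $a$
is the difference of the flat connections of the two charts, and these differences
represent the Atiyah class.
\end{proof}

\subsection{The K\"ahler identities}

\begin{proof}[Proof of Theorem \ref{thm:package}]
Identify $K=K(X)$ with the harmonic $(0,\bullet)$-forms with values in $W(T)$, and
let $\Pi$ be the harmonic projection. The groups $G_B$ and $G_F$ act on $W(T)$ by
parallel automorphisms. By Proposition \ref{prop:pure}, the three commuting groups
$G_B$, $G_F$, $G_S$ all commute with $\Pi$. The first two act on $K$ by vertex
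algebra automorphisms. After multiplying $Q$ by a nonzero constant, we have
$Q=\Pi\hat Q$, where
\begin{equation}\label{eq:Qhat}
\hat Q=R^i_{jk\bar l}\,\theta^l\Bigl(
{\sum_{m,m'}}'\frac{1}{2mm'}\,\alpha^j_m\alpha^k_{m'}\beta_{i,-m-m'}
-{\sum_m}'\frac1m\,\alpha^j_m(c^kb_i)_{-m}\Bigr).
\end{equation}
We work in a fixed conformal weight, where $K$ is finite dimensional.

\emph{Step 1: symmetries of $Q$.} The operator $\hat Q$ has weight $0$ for $G_F$.
The lowering operator $b_i\mapsto\sigma_{ih}c^h$ kills it, because
$\sigma_{ih}R^i_{jk\bar l}$ is symmetric in $h,k$ and $c^kc^h$ is antisymmetric.
So $Q$ is $G_F$-invariant.

For $G_B$ the operator $\hat Q$ has weight $-1$. The lowering operator
$\beta_i\mapsto\sigma_{ih}\alpha^h$ kills the second term of \eqref{eq:Qhat}. It
sends the first to a sum of commuting products
$\alpha^j_m\alpha^k_{m'}\alpha^h_{m''}$ with $m+m'+m''=0$, contracted with a
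totally symmetric tensor by \eqref{eq:curv}. This sum vanishes, since
\[ \frac1{mm'}+\frac1{m'm''}+\frac1{m''m}=\frac{m+m'+m''}{mm'm''}=0. \]
For $G_S$ the operator $\hat Q$ is a highest weight vector of weight $1$, because
each $\theta^l$ is.

Hence there is a $G_B\times G_S$-equivariant linear map $x\mapsto Q_x$ from
$\CC^2\otimes\CC^2$ to $\End K$, with $Q=Q_v$ for an extreme weight vector $v$.

\emph{Step 2: the adjoint.} Take the pointwise adjoint of \eqref{eq:Qhat}, and
change the signs of $m$ and $m'$. Using $(c^ib_k)_{-m}=-(b_kc^i)_{-m}$ we get
\[ \hat Q^\dagger=\overline{R^i_{jk\bar l}}\;\iota_l\Bigl(
{\sum_{m,m'}}'\frac{1}{2mm'}\,\beta_{j,m}\beta_{k,m'}\alpha^i_{-m-m'}
-{\sum_m}'\frac1m\,\beta_{j,m}(b_kc^i)_{-m}\Bigr). \]
By \eqref{eq:weyl} and the second identity in \eqref{eq:curv}, this is the
conjugate of $\hat Q$ by $u_Bu_Fu_S$. Since $Q$ is $G_F$-invariant, it follows
that
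\[ Q^\dagger=Q_{u_Bu_Sv}. \]

\emph{Step 3: the identities.} We have
\[ S^2(\CC^2\otimes\CC^2)=(S^2\CC^2\otimes S^2\CC^2)\oplus\CC, \]
and $v^2$ generates the first summand. Since $Q^2=0$, the anticommutator vanishes
on that summand. Therefore
\begin{equation}\label{eq:clifford}
[Q_x,Q_y]=\langle x,y\rangle\,\Delta,\qquad \Delta=[Q,Q^\dagger].
\end{equation}
Here $\langle\,,\rangle$ is the invariant symmetric form normalized by
$\langle v,u_Bu_Sv\rangle=1$, and $\Delta$ commutes with $G_B\times G_S$. As
$\Delta$ commutes with $Q$, it commutes with every $Q_x$. The subspace
$\ker\Delta=\ker Q\cap\ker Q^\dagger$ maps isomorphically onto $H(K,Q)$. It is
stable under $G_B\times G_S$, so every $Q_x$ vanishes on it.

Put $Q'=u_BQu_B^{-1}$. This is a derivation of $K$. By \eqref{eq:clifford},
\[ [Q,Q']=[Q',Q^\dagger]=0,\qquad [Q',Q'^\dagger]=\Delta. \]
If $Qa=Q'a=0$, these relations give
\[ \Delta^2a=QQ^\dagger Q'Q'^\dagger a=-QQ'Q^\dagger Q'^\dagger a. \]
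The operator $\Delta$ is invertible on $(\ker\Delta)^\perp$, so
\begin{equation}\label{eq:ddbar}
\cZ:=\ker Q\cap\ker Q'=\ker\Delta\oplus\im(QQ').
\end{equation}

\emph{Step 4: conclusions.} We identify $\cH(X)$ with $H(K,Q)$ by Theorem
\ref{thm:brst}.

The modes of $J,G^\pm,J^\pm$ act on harmonic forms through their action on $W$, so
$K$ is a unitary $N=4$ module. These modes supercommute with $Q$, because the
generators are $Q$-closed and $Q$ is a derivation. The subquotient $H(K,Q)$ is
therefore unitary. This proves (1).

The normally ordered product with $\bar\sigma$ preserves the filtration of
$\cH(X)$. On $\gr\cH(X)=H(K,Q)\simeq\ker\Delta$ it induces the raising operator of
$G_S$. The part of cohomological degree $q$ has weight $q-n$. So the map in (2) is
bijective on the associated graded, by the representation theory of $SL_2$, and
hence it is bijective.

Finally, $\cZ$ is a vertex subalgebra of $K$. The span of $Q$ and $Q'$ is stable
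under $G_B\times G_F$, and $QQ'$ is invariant. So $\cZ$ and $\im(QQ')$ are stable
under $G_B\times G_F$. By \eqref{eq:ddbar}, the homomorphism of vertex algebras
$\cZ\to H(K,Q)$ is onto, with kernel $\im(QQ')$. Hence $G_B\times G_F$ acts on
$H(K,Q)$ by automorphisms. In cohomological degree $0$ we have $Q^\dagger=0$, so
$\ker Q=\ker\Delta\subset\cZ$ there. On the $N=4$ subalgebra the action is thus the
one on $W$. This proves (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMP} P.~Aspinwall, I.~Melnikov and R.~Plesser, \emph{$(0,2)$ elephants},
JHEP 01 (2012), 060.

\bibitem{BG} C.~Beem and N.~Garner, \emph{On the semi-infinite cohomology of
graded-unitary vertex algebras}, arXiv:2509.10364.

\bibitem{BLL} C.~Beem, M.~Lemos, P.~Liendo, W.~Peelaers, L.~Rastelli and
B.~van Rees, \emph{Infinite chiral symmetry in four dimensions}, Comm. Math. Phys.
336 (2015), 1359--1433.

\bibitem{Borisov} L.~Borisov, \emph{Vertex algebras and mirror symmetry}, Comm.
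Math. Phys. 215 (2001), 517--557.

\bibitem{BL} L.~Borisov and A.~Libgober, \emph{Elliptic genera of toric varieties
and applications to mirror symmetry}, Invent. Math. 140 (2000), 453--485.

\bibitem{BFK} W.~Boucher, D.~Friedan and A.~Kent, \emph{Determinant formulae and
unitarity for the $N=2$ superconformal algebras in two dimensions or exact results
on string compactification}, Phys. Lett. B 172 (1986), 316--322.

\bibitem{Heluani} R.~Heluani, \emph{Recent advances and open questions on the susy
structure of the chiral de Rham complex}, arXiv:1702.02205.

\bibitem{HZ} R.~Heluani and M.~Zabzine, \emph{Generalized Calabi-Yau manifolds and
the chiral de Rham complex}, arXiv:0812.4855.

\bibitem{HZ2} R.~Heluani and M.~Zabzine, \emph{Superconformal structures on
generalized Calabi-Yau metric manifolds}, arXiv:1006.2773.

\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om and M.~Ro\v cek,
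\emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. 108 (1987),
535--589.

\bibitem{Huybrechts} D.~Huybrechts, \emph{The K\"ahler cone of a compact
hyperk\"ahler manifold}, Math. Ann. 326 (2003), 499--513.

\bibitem{Kac} V.~Kac, \emph{Vertex algebras for beginners}, 2nd ed., Amer. Math.
Soc., 1998.

\bibitem{KW} V.~Kac and M.~Wakimoto, \emph{Quantum reduction and representation
theory of superconformal algebras}, Adv. Math. 185 (2004), 400--458.

\bibitem{KL} D.~Kaledin and M.~Lehn, \emph{Local structure of hyperk\"ahler
singularities in O'Grady's examples}, Mosc. Math. J. 7 (2007), 653--672.

\bibitem{Kapranov} M.~Kapranov, \emph{Rozansky-Witten invariants via Atiyah
classes}, Compositio Math. 115 (1999), 71--113.

\bibitem{Kapustin} A.~Kapustin, \emph{Chiral de Rham complex and the half-twisted
sigma-model}, arXiv:hep-th/0504074.

\bibitem{LS} A.~Linshaw and B.~Song, \emph{The global sections of chiral de Rham
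complexes on compact Ricci-flat K\"ahler manifolds II}, arXiv:2109.08338.

\bibitem{MSV} F.~Malikov, V.~Schechtman and A.~Vaintrob, \emph{Chiral de Rham
complex}, Comm. Math. Phys. 204 (1999), 439--473.

\bibitem{Markman} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler
varieties of $K3^{[n]}$-type are algebraic}, arXiv:2204.00516.

\bibitem{RW} J.~Roberts and S.~Willerton, \emph{On the Rozansky-Witten weight
systems}, arXiv:math/0602653.

\bibitem{Simpson} C.~Simpson, \emph{Mixed twistor structures},
arXiv:alg-geom/9705006.

\bibitem{Song1} B.~Song, \emph{Chiral Hodge cohomology and Mathieu moonshine},
arXiv:1705.04060.

\bibitem{Song2} B.~Song, \emph{The global sections of chiral de Rham complexes on
compact Ricci-flat K\"ahler manifolds}, arXiv:1809.10320.

\bibitem{V1} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler
manifold}, J. Algebraic Geom. 5 (1996), 633--669.

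\bibitem{V2} M.~Verbitsky, \emph{Cohomology of compact hyperk\"ahler manifolds and
its applications}, Geom. Funct. Anal. 6 (1996), 601--611.

\bibitem{V3} M.~Verbitsky, \emph{Mirror symmetry for hyper-K\"ahler manifolds}, in
Mirror symmetry III, AMS/IP Stud. Adv. Math. 10, 1999, 115--156.

\bibitem{V4} M.~Verbitsky, \emph{Coherent sheaves on general K3 surfaces and tori},
Pure Appl. Math. Q. 4 (2008), 651--714.

\bibitem{Wendland1} K.~Wendland, \emph{K3 en route from geometry to conformal field
theory}, arXiv:1503.08426.

\bibitem{Wendland2} K.~Wendland, \emph{Hodge-elliptic genera and how they govern K3
theories}, arXiv:1705.09904.

\end{thebibliography}
\end{document}
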